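# Steady bubbles in an ideal fluid: from the sphere to pinch-off, and the maximal Weber number

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1981 Miksis, Vanden-Broeck and Keller computed the axisymmetric bubbles that translate steadily through an ideal liquid with surface tension. They found that the bubble flattens, that its poles are pushed in until they touch, and that there is a maximal Weber number. We prove that a continuous path of solutions leads from the sphere to a smooth bubble whose poles touch. We prove that there is a maximal Weber number among bubbles that meet each line parallel to the motion at most twice. Without this restriction there is none: every positive Weber number admits infinitely many embedded steady bubbles of spherical topology. The main tool is a new maximum principle for axisymmetric potential flow.

## 1. Introduction

A bubble $\Omega\subset\mathbb R^3$ with boundary $S$ translates at speed $U$ through an ideal liquid of density $\rho$, with surface tension $\sigma$. In the frame of the bubble the liquid has velocity $Uu$. Here $u$ is the irrotational, divergence-free field outside $\Omega$ that is tangent to $S$ and tends to $e_z$ at infinity. The laws of Bernoulli and Young–Laplace give
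$$H=\lambda+\beta q^2\quad\text{on }S,\qquad q=|u|,\quad \beta=\frac{\rho U^2}{2\sigma}.\tag{1.1}$$
The constant $\lambda$ is unknown, and $H$ is the sum of the principal curvatures, so $H=2$ on the unit sphere. If $|\Omega|=\frac43\pi R^3$, the Weber number is
$$\mathrm{We}=\rho U^2R/\sigma=2\beta R.$$
The same equation describes a drop of any density without internal circulation.

We use cylindrical coordinates $(r,z)$. A *body* is a bounded axisymmetric domain whose boundary is an embedded $C^{1,1}$ sphere. A *steady bubble* is a smooth body satisfying (1.1) with $\beta\ge0$. We write $\nu=(\nu_r,\nu_z)$ for the outer normal, $\kappa_1$ for the curvature of the meridian, and $\kappa_2=\nu_r/r$.

### Previous results

Moore [16] and El Sawi [7] predicted a maximal Weber number from spheroidal approximations. Miksis, Vanden-Broeck and Keller [14] solved (1.1) numerically. They found that the bubble becomes oblate, develops dimples, and finally touches itself at the poles. They also concluded that no steady axisymmetric bubble exists above a certain Weber number, about $1.6$ in our normalization. Benjamin [1] developed the Hamiltonian theory and its virial identities.

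The rigorous existence theory is perturbative.

- Meyer, Niebel and Seis [12] constructed nearly spherical solutions of (1.1) for small $\mathrm{We}$. They also constructed nearly spherical drops with internal vorticity, and remarked that solutions might not exist outside the perturbative regime.
- Gebhard, Niebel and Seis [9] constructed nearly spherical spiralling bubbles, again for small $\mathrm{We}$.
- Meyer and Seis [13] constructed thin rings.

Niebel [17] notes that no axisymmetric irrotational solutions of spherical topology are known beyond the nearly spherical branch. He asks whether every solution with small Weber number belongs to it.

Global continuation theorems for related capillary problems [8, 15] end with a list of possible degenerations. The self-touching steady capillary flows known to us are planar. They are explicit [4, 5] or perturbations of explicit solutions [3].

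### New results

**Theorem A (from the sphere to pinch-off).** There is a continuous injective path $[0,1]\ni t\mapsto(S_t,\beta_t,\lambda_t)$ of solutions of (1.1), with
$$S_t=\{|z|=h_t(r),\ 0\le r\le1\},$$
that has the following properties.

1. $S_0$ is the unit sphere and $\beta_0=0$. For $t>0$ we have $\beta_t>0$. For $t<1$, $S_t$ is a smooth embedded sphere.
2. $S_1$ is a smooth immersed sphere whose only self-contact is between its poles:
$$h_1(0)=0,\qquad h_1''(0)>0,\qquad h_1>0\ \text{ on }(0,1).$$
The flow is smooth up to each sheet.
3. For $t>0$, $S_t$ lies in the closed unit ball, and $\kappa_1>\kappa_2$ away from the poles.
4. We have $-4<\lambda_t\le2$, with $\lambda_0=2$ and $\lambda_1<0$. If $\lambda_t\ge0$, the bubble is convex. If $\lambda_t<0$, then $h_t$ increases to a single maximum and then decreases, and the dimple is inclined by at most $60^\circ$.

Continuity of $S_t$ means $C^2$ continuity of the meridians, parametrized proportionally to arclength.

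Call a body *simple* if every line parallel to the axis meets its boundary in at most two points. The embedded bubbles of Theorem A are simple.

**Theorem B (maximal Weber number).** Every simple steady bubble lies in the closed ball that has the bubble's equator as a great circle, and satisfies $\mathrm{We}<20$. No fore-and-aft symmetry is assumed.

**Theorem C (no maximal Weber number in general).** There is a universal constant $C_*$ with the following property. For every $W>0$ and every integer $N\ge\max(2,C_*W^3)$, there is a steady bubble $\{r<f(z)\}$ with $\mathrm{We}=W$ such that $f$ has exactly $N$ local maxima.

Theorem A establishes the scenario computed in [14]. Theorems B and C show that the nonexistence asserted there at large Weber number is true for simple bubbles and false in general. Theorem C also answers Niebel's question in the negative.

The constant $20$ is not sharp. We make no claim about uniqueness of the path or about stability, and we do not treat internal vorticity.

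The key step is Proposition 3.2. It says that on any body with $\kappa_1\ge\kappa_2$ the surface speed satisfies a monotonicity inequality. By (1.1), this inequality gives back $\kappa_1\ge\kappa_2$ with room to spare. It therefore persists under continuation, and it excludes every degeneration except contact of the poles.

Below, $c$ and $C$ denote positive universal constants. We use standard elliptic theory as in [10].

## 2. Preliminaries

Let $\Omega$ be a body. Let $\Gamma$ be its meridian, oriented from the top pole to the bottom pole, so that its unit tangent is $(\nu_z,-\nu_r)$. Let $D$ be the part of the half-plane $\{r>0\}$ occupied by liquid. It is simply connected. Unless stated otherwise, $\Delta$ and $\operatorname{div}$ are the planar operators in $(r,z)$.

### The five-dimensional potential

We use the classical lift to five dimensions [19]. Regard $r$ as the radial variable of $\mathbb R^4$, so that $\Omega$ defines a body $\hat\Omega\subset\mathbb R^5$. Let $w$ be harmonic outside $\hat\Omega$, zero on $\partial\hat\Omega$, and tend to $1$ at infinity. Then
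$$\Delta w+\frac3r w_r=0,\qquad 0<w<1\quad\text{in }D.$$
Moreover $\nabla w=O(|x|^{-4})$ at infinity, and $|\nabla w|>0$ on $\Gamma$ by Hopf's lemma. The Stokes stream function of $u$ is $r^2w/2$, so
$$u_r=-\tfrac r2w_z,\qquad u_z=w+\tfrac r2w_r,\qquad q=\tfrac r2|\nabla w|\ \text{ on }\Gamma.\tag{2.1}$$
If $\Omega$ lies in the unit ball, comparison and monotonicity of capacity give
$$w\ge1-|x|^{-3},\qquad \iint_D|\nabla w|^2r^3\,dr\,dz\le4.\tag{2.2}$$

A $C^{1,1}$ solution of (1.1) is smooth. Indeed, if $S\in C^{j,\alpha}$ with $j\ge 1$ and $0<\alpha<1$, then $q^2\in C^{j-1,\alpha}$, and (1.1) gives $S\in C^{j+1,\alpha}$.

### The force function

The equation for $w$ says that the form
$$dT=\frac{r^3}{4}\left(|\nabla w|^2\,dr-2w_r\,dw\right)\tag{2.3}$$
is closed. It vanishes on the axis and is $O(|x|^{-5})$ at infinity. Hence it has a primitive $T$ on $\overline D$ that vanishes at infinity and on both pieces of the axis.

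Along $\Gamma$ we have $dT=q^2r\,dr$. On $\Gamma$ put
$$y=\frac{2T}{r^2},\qquad\text{so that}\qquad dy=\frac2r\,(q^2-y)\,dr.\tag{2.4}$$
At a pole, $y/r^2\to|\nabla w|^2/8$.

On any surface of revolution, $d(r\nu_r)=Hr\,dr$. Integrating (1.1) from the top pole therefore gives
$$\kappa_2=\tfrac12(\lambda+\beta y),\qquad \kappa_1-\kappa_2=\beta(q^2-y).\tag{2.5}$$

### Two virial identities

Let $\zeta=c_1re_r+c_2ze_z$. In $\mathbb R^5$ we have Rellich's identity
$$\operatorname{div}\left(|\nabla w|^2\zeta-2(\zeta\cdot\nabla w)\nabla w\right)=(4c_1+c_2)|\nabla w|^2-2c_1w_r^2-2c_2w_z^2 .$$
Integrating it outside $\hat\Omega$ and using (2.1), we obtain
$$\int_Sq^2\,\zeta\cdot\nu\,dA=\frac\pi2\iint_D\left[(2c_1+c_2)w_r^2+(4c_1-c_2)w_z^2\right]r^3\,dr\,dz .$$
Multiply (1.1) by $\zeta\cdot\nu$ and use $\int_SH\,\zeta\cdot\nu=\int_S\operatorname{div}_S\zeta$. The choices $(c_1,c_2)=(1,1)$ and $(1,-2)$ give
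$$2|S|=3\lambda|\Omega|+\frac{3\pi}2\beta\iint_D|\nabla w|^2r^3\,dr\,dz,\tag{2.6}$$
$$\int_S(2\nu_z^2-\nu_r^2)\,dA=3\pi\beta\iint_Dw_z^2\,r^3\,dr\,dz.\tag{2.7}$$

## 3. A maximum principle for oblate bodies

In this section $\Omega$ is any smooth body. Equation (1.1) is not used.

**Lemma 3.1.** The function $w$ has no critical point in $D$.

*Proof.* Extend $w$ by zero to the body. Suppose that $\nabla w(x_0)=0$ with $x_0\in D$, and put $w_0=w(x_0)$.

By the maximum principle in $\mathbb R^5$, every component of $\{w>w_0\}$ is unbounded, and every component of $\{w<w_0\}$ contains the body. Since $w\to1$ at infinity, both sets are connected. So are their projections to $\{r\ge0\}$.

The first nonzero Taylor term of $w-w_0$ at $x_0$ is a planar harmonic polynomial of degree at least two. Hence four short segments issue from $x_0$ on which $w-w_0$ has alternating signs. Join the two positive segments inside $\{w>w_0\}$. This produces a Jordan curve through $x_0$ that separates the two negative segments. That contradicts the connectedness of $\{w<w_0\}$. ∎

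**Proposition 3.2.** If $\kappa_1\ge\kappa_2$ on $\Gamma$, then $q^2\ge2y$ on $\Gamma$.

*Proof.* Consider
$$J=r^4|\nabla w|^2-16\,T .$$
This function is continuous on $\overline D$ and vanishes on the axis and at infinity. On $\Gamma$ it equals $4r^2(q^2-2y)$. We show that $J\ge0$.

By Lemma 3.1 we may write
$$n=\frac{\nabla w}{|\nabla w|}=(\sin\theta,\cos\theta),\qquad \tau=(\cos\theta,-\sin\theta).$$
Let $\theta_n$ and $\theta_\tau$ be the derivatives of $\theta$ in these directions. Then $\operatorname{div}n=\theta_\tau$ and $\operatorname{div}\tau=-\theta_n$. The equation for $w$ and the identity $\operatorname{div}(|\nabla w|\tau)=0$ become
$$\partial_n\log|\nabla w|=-\theta_\tau-\frac{3\sin\theta}r,\qquad \partial_\tau\log|\nabla w|=\theta_n .$$

By (2.3), $\nabla J=r^4\nabla|\nabla w|^2+8r^3w_r\nabla w$. Therefore
$$Y:=\frac{\nabla J}{2r^4|\nabla w|^2}=\nabla\log|\nabla w|+\frac{4\sin\theta}{r}\,n=\Big(\frac{\sin\theta}r-\theta_\tau\Big)n+\theta_n\tau.\tag{3.1}$$
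The field $\theta_n\tau-\theta_\tau n$ is the rotated gradient of $\theta$, so it is divergence-free. It follows that
$$\operatorname{div}Y=\operatorname{div}\Big(\frac{\sin\theta}r\,n\Big)=\frac{\cos\theta}r\,\theta_n+\frac{\sin\theta}r\Big(\theta_\tau-\frac{\sin\theta}r\Big)=\frac{\tau\cos\theta-n\sin\theta}{r}\cdot Y .$$
Thus $J$ solves a homogeneous equation $\Delta J+B\cdot\nabla J=0$, with $B$ locally bounded on $\overline D\cap\{r>0\}$.

On $\Gamma$ we have $n=\nu$ and $\theta_\tau=\kappa_1$. So (3.1) gives
$$\partial_\nu J=-2r^4|\nabla w|^2(\kappa_1-\kappa_2)\le0 .$$
If $\inf J<0$, the infimum is attained at a point with $r>0$. By the strong maximum principle this point lies on $\Gamma$. Since $\nu$ points into $D$, Hopf's lemma gives $\partial_\nu J>0$ there, a contradiction. ∎

For a ball, $J\equiv0$ and $q^2=2y$.

## 4. A priori estimates

Let $\mathcal G$ be the class of steady bubbles $\{|z|<h(r),\ r<1\}$ such that $h$ is smooth and positive on $[0,1)$, $h(1)=0$, and
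$$q^2\ge2y\quad\text{on }\Gamma .$$
On the upper half of $\Gamma$ we regard all quantities as functions of $r$. Write $k=\kappa_2$, $s=\nu_r=rk$ and $\Lambda=-\lambda/2$. Then
$$\kappa_1=s',\qquad h'=-\frac{s}{\sqrt{1-s^2}},\qquad k(0)=-\Lambda,\qquad k(1)=1 .$$
By (2.4), the positive function $y/r^2$ is nondecreasing. By (2.5),
$$\frac{k+\Lambda}{r^2}\ \text{ is nondecreasing},\qquad rk'\ge\beta y=2(k+\Lambda)\ge0.\tag{4.1}$$
In particular $k$ is strictly increasing if $\beta>0$. If $\beta=0$, the bubble is the unit ball.

**Lemma 4.1 (shape).** Every bubble in $\mathcal G$ satisfies
$$-4<\lambda\le2,\qquad -\tfrac{\sqrt3}2\le s\le r,\qquad h\le\sqrt{1-r^2}.$$
There is $r_*\in[0,1)$ such that $h$ is increasing on $[0,r_*]$, and decreasing and concave on $[r_*,1]$. Moreover $r_*=0$ if and only if $\lambda\ge0$.

*Proof.* Since $k\le1$, we have $\lambda\le2$ and $s\le r$. Integration gives $h\le\sqrt{1-r^2}$. Also $s'\ge k$, so $h$ is concave wherever $k\ge0$. This settles the case $\lambda\ge0$.

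Now let $\Lambda>0$, and let $r_*$ be the unique zero of $k$. On $[r_*,1]$, (4.1) gives $s'\ge2\Lambda$. Hence
$$h(r_*)\le\frac1{2\Lambda}\int_0^1\frac{s\,ds}{\sqrt{1-s^2}}=\frac1{2\Lambda}.\tag{4.2}$$
On $[0,r_*]$ we have $h'\ge0$ and $s'\ge-\Lambda$, so $\big(\sqrt{1-s^2}\big)'=h's'\ge-\Lambda h'$. Since $h(0)>0$, it follows that
$$1-\sqrt{1-s^2}\le\Lambda h(r_*)\le\tfrac12 .$$
This is the lower bound on $s$.

By (4.1), $|s|\ge\Lambda r(1-r^2/r_*^2)$ on $[0,r_*]$, and $\Lambda/r_*^2\le1+\Lambda$. Therefore
$$h(r_*)\ge\int_0^{r_*}|s|\,dr\ge\frac{\Lambda r_*^2}4\ge\frac{\Lambda^2}{4(1+\Lambda)} .$$
With (4.2) this yields $\Lambda^3\le2(1+\Lambda)$, so $\Lambda<2$. ∎

**Lemma 4.2 (no collapse).** There are universal constants $C$ and $h_0>0$ such that $\beta\le C$ and $h(r_*)\ge h_0$ throughout $\mathcal G$.

*Proof.* Since $s\ge-2r$, the ball of radius $\frac12$ in $\mathbb R^5$ that touches the top pole from above lies in the liquid. So do its upward translates. By (2.2), $w\ge\frac78$ at height $2$ above the pole. Harnack's inequality and the Hopf barrier give $|\nabla w|\ge c$ at the pole. Since $y/r^2$ is nondecreasing,
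$$y\ge cr^2 .$$
Now $\beta y(1)=2-\lambda<6$ gives $\beta\le C$.

By (4.1), $k'\ge c\beta$ on $[\frac12,1]$. Hence
$$2h(r_*)\ge\int_0^1|h'|\,dr\ge\frac12\int_{1/2}^1|k|\,dr\ge c\beta .$$
On the other hand, $|S|\ge2\pi$, $|\Omega|\le2\pi h(r_*)$ and $\lambda\le2$. So (2.6) and (2.2) give
$$4\pi\le12\pi h(r_*)+6\pi\beta\le Ch(r_*).\qquad∎$$

**Lemma 4.3 (no corners).** Throughout $\mathcal G$ we have $q+|\kappa_1|+|\kappa_2|\le C$.

*Proof.* We know that $|\kappa_2|\le2$. Put $M=1+\max|\kappa_1|$. Fix $x_0=(r_0,z_0)$ on the upper half of $\Gamma$, with $r_0>0$.

*Step 1: a uniform Lipschitz chart.* We claim that, in suitably rotated coordinates, there is a graph through $x_0$ with universal Lipschitz constant and the following property. Within the disc $B(x_0,cr_0)$, the graph lies in $\Gamma$, and the region $D_0$ above it lies in $D$.

If $r_0\le1-h_0^2/4$, take the graph of $h$. Lemma 4.1 gives $|h'|\le2/\sqrt{1-r^2}$, which is uniformly bounded in the disc when $c$ is small.

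Otherwise, consider the convex set $\{r_*\le r\le 1,\ |z|\le h(r)\}$. It lies in the unit disc. Since $h_0\le h(r_*)\le\sqrt{1-r_*^2}$, we have $r_*\le1-h_0^2/2$. The set contains the triangle with vertices $(r_*,\pm h_0)$ and $(1,0)$, and hence a disc of universal radius. Its boundary is therefore uniformly Lipschitz. For small $c$, the disc $B(x_0,cr_0)$ does not meet the line $r=r_*$. This proves the claim.

*Step 2: decay with exponent above $\frac12$.* In polar coordinates $(\varrho,\phi)$ about $x_0$, the set $D_0$ lies in a sector $|\phi|\le\phi_0$, with universal $\phi_0<\pi$. Fix $\alpha\in(\frac12,1)$ with $\alpha\phi_0<\pi/2$.

The function $v=r^{3/2}w$ satisfies $\Delta v=\frac34r^{-2}v\ge0$. It vanishes on the graph and is at most $Cr_0^{3/2}$ in $D_0$. Comparison with a multiple of the harmonic function $\varrho^\alpha\cos\alpha\phi$ gives
$$w\le C(\varrho/r_0)^\alpha\quad\text{in }D_0 .$$

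*Step 3: absorption.* Let $d$ be a small universal multiple of $r_0/M$. After dilation by $1/d$ about $x_0$, the graph has bounded $C^2$ norm and the equation for $w$ has bounded coefficients. The boundary gradient estimate gives
$$q(x_0)=\frac{r_0}2|\nabla w(x_0)|\le C\,\frac{r_0}{d}\Big(\frac d{r_0}\Big)^\alpha\le CM^{1-\alpha}.$$
Since $\kappa_1=\lambda+\beta q^2-\kappa_2$, we obtain $M\le C+CM^{2-2\alpha}$. As $2-2\alpha<1$, it follows that $M\le C$. ∎

## 5. Proof of Theorem A

We write (1.1) as a fixed point equation for $g=\beta q^2$. The equation will remain meaningful when the two sheets cross, so that contact occurs in the interior of its domain of definition. The use of analyticity to obtain paths follows the approach of Dancer and Buffoni–Toland [2].

### Surfaces with prescribed mean curvature

Put $r=\sin\xi$, and let $X=C^{1/2}([0,\pi/2])$ in the variable $\xi$. For $g\in X$, regarded also as a function of $r$, define
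$$\lambda=2-2\int_0^1g\,r\,dr,\qquad k(r)=\int_0^1\big(\lambda+g(tr)\big)\,t\,dt,\qquad s=rk,\qquad b=\frac{1-s^2}{1-r^2}.$$
Then $s(1)=1$ and $s'=\lambda+g-k$.

The functions $k$, $s'$ and $(1-s)/(1-r^2)$ belong to $X$ and depend continuously and affinely on $g$. For $k$ this follows from the averaging formula near $r=0$, and from its $C^1$ dependence on $r$ elsewhere. For the last function, use the variable $\omega=\cos\xi$ near $r=1$. In that variable it equals $\int_0^1(s'/r)(t\omega)\,t\,dt$.

Hence $g\mapsto b$ is a polynomial map $X\to X$, and
$$\mathcal O=\{g\in X:\ \min b>0\}$$
is an open set containing $0$. For $g\in\mathcal O$ put
$$h(\sin\xi)=Z(\xi)=\int_\xi^{\pi/2}\frac{s}{\sqrt b}\,d\xi ,$$
and extend $Z$ to $[0,\pi]$ oddly about $\pi/2$. Then $Z\in C^{1,1/2}$ depends analytically on $g$, and $Z'(0)=0$.

The curve $(\sin\xi,Z(\xi))$ has speed $b^{-1/2}$, and its normal has radial component $s$. It generates an immersed $C^2$ sphere $S_g$ with
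$$\kappa_1=s',\qquad\kappa_2=k,\qquad H=\lambda+g.$$
We have $h>0$ just inside the equator, but we allow $h$ to vanish or change sign elsewhere.

### The flow

Let $w$ be the harmonic function in
$$D_g^+=\{r<1,\ z>h(r)\}\cup\{r\ge1,\ z>0\}\subset\mathbb R^5$$
that vanishes on the graph of $h$, satisfies $w_z=0$ on $\{z=0,\ r>1\}$, and tends to $1$ at infinity. It is constructed in the next proof, and it is unique by the maximum principle. If $h>0$ on $[0,1)$, its even extension is the function $w$ of Section 2. On the graph of $h$ put
$$m(g)=|\nabla w|^2>0,\qquad Q(g)=r^2m(g)/4 .$$

**Lemma 5.1.** The maps $m,Q:\mathcal O\to X$ are real analytic. If $\|g\|_\infty\le j$ and $b\ge1/j$, then $\|Q(g)\|_{C^{3/4}}\le C(j)$. In particular, $Q$ is locally compact.

*Proof.* Let $E=\{x=(x',z)\in\mathbb R^5:|x|\ge1\}$, with polar angle $\xi$. Take a smooth nonincreasing function $\chi$ with $\chi(1)=1$, $\chi'(1)<0$ and $\chi=0$ on $[2,\infty)$. Define
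$$\Xi_g(x)=\Big(x',\ \chi(|x|)Z(\xi)+Lz\big(1-\chi(|x|)\big)\Big).$$
The $z$-derivative of $z(1-\chi)$ is positive except on the equator of $\partial E$. There the $z$-derivative of $\chi Z$ is positive. So for large $L$, locally uniformly in $g$, the $C^{1,1/2}$ map $\Xi_g$ has Jacobian bounded below. It maps the upper half of $E$ diffeomorphically onto $\overline{D_g^+}$.

The matrix
$$A_g=\det(D\Xi_g)\,D\Xi_g^{-1}D\Xi_g^{-T}$$
is uniformly elliptic, is constant for $|x|\ge2$, and depends analytically on $g$ in $C^{1/2}(E)$. Let $v\in\dot H_0^1(E)$ solve
$$\operatorname{div}(A_g\nabla v)=\operatorname{div}(A_g\nabla\chi)\quad\text{in }E\subset\mathbb R^5.$$
Then $v$ is even in $z$, and $w\circ\Xi_g=1-\chi+v$ defines the required function $w$.

Fix $g_0$. By the energy and Schauder estimates, the solution operator $F\mapsto\nabla v$ of $\operatorname{div}(A_{g_0}\nabla v)=\operatorname{div}F$ is bounded on $L^2\cap C^{1/2}$. A Neumann series in $A_g-A_{g_0}$ now shows that $\nabla v$ is analytic in $g$. Hence so are $m$ and $Q$.

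Finally, suppose that $\|g\|_\infty\le j$ and $b\ge1/j$. Then $S_g$ has bounded curvature and $|h'|\le\sqrt{j/(1-r^2)}$. After even reflection near the equator, the liquid region has $C^2$ boundary charts whose size and norm depend only on $j$. Since $0\le w\le1$, the local $C^{1,3/4}$ boundary estimate gives the stated bound. ∎

### The solution set

Let
$$\Sigma=\{(\beta,g)\in[0,\infty)\times\mathcal O:\ g=\beta Q(g)\}.$$
Its elements give solutions of (1.1), which are smooth by the local bootstrap of Section 2. Its only element with $\beta=0$ is the sphere $(0,0)$.

By Lemma 5.1, $DQ$ is compact, so the analytic map $g-\beta Q(g)$ has Fredholm derivative. Lyapunov–Schmidt reduction identifies $\Sigma$ locally with a semianalytic subset of a Euclidean space. Such sets are locally path connected, because they can be triangulated [18]. Thus the component $\Sigma_0$ of $(0,0)$ is open in $\Sigma$ and path connected.

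The component $\Sigma_0$ is not compact. Otherwise it would have a bounded relatively open neighbourhood $\mathcal U$ in $[0,\infty)\times X$, with closure in $[0,\infty)\times\mathcal O$, such that $Q$ is compact on $\overline{\mathcal U}$ and $\Sigma\cap\overline{\mathcal U}=\Sigma_0$. By homotopy invariance [6], the Leray–Schauder degree of $I-\beta Q$ on the slices of $\mathcal U$ would not depend on $\beta$. But it equals $1$ for $\beta=0$ and $0$ for large $\beta$.

Let $\Sigma^+\subset\Sigma$ consist of the solutions that belong to $\mathcal G$, that is, those with $h>0$ on $[0,1)$ and $q^2\ge2y$. It contains the sphere.

**The set $\Sigma^+$ is open in $\Sigma$.** The functions
$$\frac{h}{\sqrt{1-r^2}}\qquad\text{and}\qquad\frac{q^2}{y}=\frac{m(r)}{2\int_0^1m(tr)\,t^3\,dt}$$
depend continuously on $g$ in $C([0,1])$. At a point of $\Sigma^+$, the first is positive on $[0,1]$ and the second is at least $2$. Nearby solutions are therefore embedded and satisfy $q^2\ge y$. By (2.5) they satisfy $\kappa_1\ge\kappa_2$. Proposition 3.2 then gives $q^2\ge2y$.

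**The set $\Sigma^+$ has compact closure in $\Sigma$.** On $\Sigma^+$, Lemma 4.1 gives $b\ge\frac14$. Lemmas 4.2 and 4.3 give $\beta+\|g\|_\infty\le C$. Lemma 5.1 then bounds $g=\beta Q(g)$ in $C^{3/4}$, which embeds compactly in $X$. Limits still have $b\ge\frac14$, so they lie in $\Sigma$.

### Conclusion

Since $\Sigma_0$ is closed in $\Sigma$ and not compact, it contains a point outside $\overline{\Sigma^+}$. Join $(0,0)$ to this point by an injective path in $\Sigma_0$. Stop the path at its first point outside the open set $\Sigma^+$, and parametrize it by $[0,1]$. By injectivity, $\beta_t>0$ for $t>0$.

At $t=1$ we have $h\ge0$ and $q^2\ge2y$ by continuity. So (4.1) holds, and $k$ is strictly increasing. Thus $h$ is either strictly decreasing, or first strictly increasing and then strictly decreasing. In both cases $h>0$ on $(0,1)$.

The endpoint is not in $\Sigma^+$, so $h(0)=0$. This rules out the first case. Hence $\lambda_1<0$ and $h''(0)=-\lambda_1/2>0$. The even extension of $w$ gives the flow outside $S_1$, smooth up to each sheet.

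Statements 3 and 4 follow from (4.1) and Lemma 4.1, whose proof needs only $h(0)\ge0$. The speed and curvature of the meridian depend continuously on $g$, which gives the asserted $C^2$ continuity. ∎

## 6. Proof of Theorem B

We need a second maximum principle. Like Proposition 3.2, it does not use (1.1).

**Lemma 6.1.** On a smooth body, $q^2\ne y$ at every point where $y$ attains its maximum over $\Gamma$.

*Proof.* Let $\mu=\max_\Gamma y>0$, and put
$$P=\frac{r^2}2(1-w)(\mu-w)-T,\qquad V=u_z-iu_r .$$
By (2.1) and (2.3), $V-w=\frac r2(w_r+iw_z)$ and $T_r+iT_z=-r(V-w)^2$. It follows that
$$P_r+iP_z=r(V-1)(V-\mu).\tag{6.1}$$
Using $\partial_zu_r=\partial_ru_z$ and $\partial_ru_r+\partial_zu_z=-u_r/r$, we obtain
$$\Delta P-\frac{P_r}r=2u_r^2 .$$
Since $1$ and $\mu$ are real, $u_r^2\le|V-1||V-\mu|=|\nabla P|/r$. Hence $|\Delta P|\le3|\nabla P|/r$. The strong maximum principle and Hopf's lemma therefore apply to $P$ in $\{r>0\}$.

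The function $P$ vanishes on the axis and at infinity. On $\Gamma$ it equals $r^2(\mu-y)/2$, which is nonnegative and not identically zero. Thus $P>0$ in $D$. At a maximum point of $y$ we have $r>0$ and $P=0$, so $\partial_\nu P>0$ there.

On $\Gamma$ we have $V=q(\nu_r+i\nu_z)$, and (6.1) gives
$$\partial_\nu P=r\left[(q^2+\mu)\nu_r-(1+\mu)q\right].$$
If $q^2=\mu$, this is at most $-rq(q-1)^2\le0$, a contradiction. ∎

Now let $\Omega$ be a simple steady bubble. Along $\Gamma$, the radius $r$ increases strictly up to a single equatorial point and then decreases strictly. Translate and scale so that this point is $(1,0)$. This does not change $\mathrm{We}$.

By (2.4), $y$ is strictly monotone near any point at which $q^2\ne y$ and near which $r$ is strictly monotone. By Lemma 6.1, $y$ is therefore maximal at the equator. By (2.5), so is $\kappa_2$. Hence $\nu_r\le r$ on all of $\Gamma$.

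On the upper arc this gives $-dz\le r\,dr/\sqrt{1-r^2}$, so $z\le\sqrt{1-r^2}$. Likewise $z\ge-\sqrt{1-r^2}$ on the lower arc. Thus $\Omega$ lies in the unit ball, and $R\le1$.

For $r<1$, the two vertical segments from $S$ to the planes $z=\pm1$ have total length at most $2$. By (2.2) and the Cauchy–Schwarz inequality,
$$\iint_Dw_z^2\,r^3\,dr\,dz\ge2\int_0^1\left(1-(1+r^2)^{-3/2}\right)^2r^3\,dr=\frac{69}8-6\sqrt2>\frac2{15}.$$
The left side of (2.7) is at most $2\int_S|\nu_z|\,dA=4\pi$. Hence $\beta<10$, and $\mathrm{We}=2\beta R<20$. ∎

## 7. Proof of Theorem C

We construct a chain of $N$ nearly round beads joined by small necks. As in Kapouleas's constructions of constant mean curvature surfaces [11], the neck sizes are set by a balance of forces. Here the tension of each neck balances the hydrodynamic repulsion between the two parts of the chain.

Take $\lambda=2$. Then (2.5) reads $r\nu_r-r^2=\beta T$. We solve for $\Theta=\beta T$ by Schauder's fixed point theorem.

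### Trial surfaces

Let $\eta=1/100$. The number $\delta\in(0,\eta]$ is chosen below. The constants $c,C$ do not depend on $N$, $\delta$ or $W$.

Let $\mathcal K\subset C([0,1])^{2N}$ consist of the tuples $\Theta=(\Theta_1,\dots,\Theta_{2N})$ of Lipschitz functions satisfying

- $0\le\Theta_j'\le\eta$ for all $j$;
- $\Theta_1(0)=\Theta_{2N}(0)=0$;
- $\Theta_{2i-1}(1)=\Theta_{2i}(1)$ for $1\le i\le N$;
- $\Theta_{2i}(0)=\Theta_{2i+1}(0)\in[\delta,\eta]$ for $1\le i<N$.

This set is nonempty, convex and compact.

For $\Theta\in\mathcal K$, define $\varepsilon_j\in[0,2\eta]$ and $a_j\in[1-4\eta,1]$ by
$$\varepsilon_j-\varepsilon_j^2=\Theta_j(0),\qquad a_j-a_j^2=\Theta_j(1).$$
Regard $\Theta_j(t)$ as a function of $r\in[\varepsilon_j,a_j]$ through $r^2=\varepsilon_j^2+t(a_j^2-\varepsilon_j^2)$. Then $0\le d\Theta_j/dr\le3\eta r$. Put
$$s_j=r+\Theta_j/r .$$

The function $\Theta_j$ agrees with $r-r^2$ at both endpoints. It differs from its linear interpolant in $r$ by at most $3\eta\min(r-\varepsilon_j,\,a_j-r)$. Hence
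$$r(1-s_j)=r-r^2-\Theta_j\ge\tfrac12(r-\varepsilon_j)(a_j-r).\tag{7.1}$$
So $0<s_j<1$ between the endpoints. At the endpoints $s_j=1$, except at the two poles, where $s_j=O(r)$.

Define the $j$-th arc by $|dz/dr|=s_j/\sqrt{1-s_j^2}$. Join the $2N$ arcs from top to bottom, with $r$ increasing on odd arcs and decreasing on even arcs. By (7.1), each arc has height at most $C$. Call the part of an arc with $\frac23\le r\le\frac34$ its *band*. Each band has height at least $c$.

The tangents match at all junctions. On each arc $\nu_r=s_j$, so
$$\kappa_1=1+\frac1r\frac{d\Theta_j}{dr}-\frac{\Theta_j}{r^2}\le2,\qquad H=2+\frac1r\frac{d\Theta_j}{dr}.\tag{7.2}$$
The curvatures are bounded in terms of $\delta$. We obtain a $C^{1,1}$ body $\Omega_\Theta=\{r<f(z)\}$, where $f\le1$ has exactly $N$ local maxima. Its equivalent radius satisfies
$$cN^{1/3}\le R(\Theta)\le CN^{1/3}.\tag{7.3}$$

**Lemma 7.1.** On $\partial\Omega_\Theta$ we have $q\le3$. At each neck we have $c\le T\le C$.

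*Proof.* *The speed.* Fix $x_0=(r_0,z_0)\in\Gamma$ with $r_0>0$. Along $\Gamma$ we have $d\nu_z/dz=\kappa_1\le2$. Equality holds on the outer half of the circle of radius $\frac12$ that is tangent to $\Gamma$ from inside at $x_0$. Since $f'=-\nu_z/\sqrt{1-\nu_z^2}$, integration from $z_0$ in both directions shows that $f$ dominates this semicircle.

Hence the smaller tangent disc of radius $r_0/2$, which stays in $\{r\ge0\}$, lies in the meridian section of the body. The ball in $\mathbb R^5$ with the same centre and radius lies in $\hat\Omega_\Theta$. Comparison with the potential of that ball gives $|\nabla w(x_0)|\le6/r_0$. By (2.1), $q\le3$.

*The upper bound.* The Cartesian components of $u$ are harmonic, so $|u|\le3$ throughout the liquid. By (2.1), $r|\nabla w|\le8$.

The function $r^{-2}$ is harmonic in $\mathbb R^5$ off the axis, and $f\le1$. Hence $0\le1-w\le r^{-2}$, and interior estimates give $|\nabla w|\le Cr^{-3}$ for $r\ge2$. Integrating (2.3) along the horizontal ray from a neck to infinity, we find
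$$T\le\frac14\int r^3|\nabla w|^2\,dr\le C .$$

*The lower bound.* In $\mathbb R^5$, the function $1-w$ is the single layer potential of the positive density $\psi=|\nabla w|$ on $\hat S=\partial\hat\Omega_\Theta$. The limits of $\nabla w$ on $\hat S$ are $\psi\nu$ from outside and $0$ from inside. The jump relation therefore gives
$$\tfrac12\psi(x)\nu(x)=\frac{3}{8\pi^2}\ \mathrm{p.v.}\!\int_{\hat S}\frac{x-\tilde x}{|x-\tilde x|^5}\,\psi(\tilde x)\,d\tilde A .$$
The truncated integrals converge boundedly, because $\hat S$ is $C^{1,1}$ and $\psi$ is Hölder continuous.

Let $\hat S^+$ and $\hat S^-$ be the parts of $\hat S$ above and below the neck. Multiply the $z$-component of this identity by $\psi(x)$ and integrate over $\hat S^+$. On the left we get $4\pi^2T$, with $T$ evaluated at the neck. On the right, the contribution of $\hat S^+\times\hat S^+$ vanishes by antisymmetry. Thus
$$4\pi^2T=\frac3{8\pi^2}\int_{\hat S^+}\int_{\hat S^-}\frac{z-\tilde z}{|x-\tilde x|^5}\,\psi(x)\psi(\tilde x)\,d\tilde A\,dA .$$
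The integrand is nonnegative. The two bands adjacent to the neck have area at least $c$, vertical separation at least $c$, and mutual distances at most $C$. It remains to show that $\psi\ge c$ on the bands.

Where $\frac12\le r\le\frac9{10}$, we have $s_j\ge\frac12$ and $|\kappa_1|\le2$. So $f'$ and $f''$ are universally bounded on an interval of universal length about each point of a band. A ball of universal radius therefore touches that point from the liquid side. Its outward horizontal translates stay in the liquid, and $w\ge\frac34$ for $r\ge2$. Harnack's inequality and the Hopf barrier give $\psi\ge c$. ∎

### The fixed point

For $\Theta\in\mathcal K$ put $\beta(\Theta)=W/(2R(\Theta))$. Define $\mathcal F(\Theta)_j(t)$ to be the value of $\beta(\Theta)T$ at the point of the $j$-th arc with parameter $t$.

The matching conditions hold for $\mathcal F(\Theta)$, because $T$ is continuous on $\Gamma$ and vanishes at both poles. From $dT=q^2r\,dr$, Lemma 7.1 and (7.3), we obtain universal constants $0<c_0\le C_0$ such that
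$$0\le\mathcal F(\Theta)_j'\le C_0WN^{-1/3},$$
and, at each neck,
$$c_0WN^{-1/3}\le\mathcal F(\Theta)_j(0)\le C_0WN^{-1/3}.$$
Take $C_*=(C_0/\eta)^3$ and $\delta=c_0WN^{-1/3}$. If $N\ge C_*W^3$, then $\mathcal F$ maps $\mathcal K$ into itself.

To check continuity, let $\Theta^{(n)}\to\Theta$ in $\mathcal K$. The radii $\varepsilon_j$ and $a_j$ converge. By (7.1) and dominated convergence, the arcs converge uniformly. For fixed $N$ and $\delta$ the surfaces are uniformly $C^{1,1}$, so they converge in $C^1$. Uniform $C^{1,\alpha}$ estimates and uniqueness for the Dirichlet problem give uniform convergence of the boundary gradients. Hence $T$ and $R$ converge.

By Schauder's theorem, $\mathcal F$ has a fixed point. For it, (7.2) gives $H=2+\beta q^2$ almost everywhere, and $2\beta R=W$. The surface is smooth by the bootstrap of Section 2. ∎
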